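# Stable causal spheres and the metric of the Lévy net

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $\alpha\in(1,2)$, the $\alpha$-Lévy net of Miller and Sheffield is a tree of geodesics glued to a stable looptree. For $\alpha=3/2$ it is a subset of the Brownian map. For other $\alpha$ it was not known whether the gluing defines a non-degenerate metric. We prove that it does for every $\alpha$. The resulting space is a geodesic Sierpiński carpet of dimension $\alpha/(\alpha-1)$, and it is the Gromov–Hausdorff–Prokhorov scaling limit of a natural family of planar maps.

We also prove that causal triangulations with $\alpha$-stable degrees converge to an explicit random sphere of the same dimension. This gives scaling limits homeomorphic to the sphere in every dimension larger than two. The proofs do not use re-rooting invariance. They describe distances through the sequences of heights that fail to occur as subsequences of a contour function.

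## 1 Introduction

### 1.1 Overview

Miller and Sheffield [MS21] characterized the Brownian map through its exploration by a growing metric ball. The set swept out by the boundary of the ball, on its way from one marked point to another, is an instance of what they call the *Lévy net*. The Lévy net can be defined for every $\alpha\in(1,2)$, and its boundary lengths form an $\alpha$-stable continuous state branching process. Only $\alpha=3/2$ is compatible with resampling the marked points.

Their paper raises two questions about other exponents.

1. Does the gluing that defines the Lévy net give a metric, or does it put distinct points at distance zero [MS21, Section 3.3]?
2. Are there continuum random surfaces, arising from other discrete models, whose exponents differ from those of the Brownian map [MS21, Section 1.1]?

We answer both for every $\alpha\in(1,2)$. The Lévy net is a non-degenerate metric space, and it is a scaling limit of planar maps. Triangulating the faces of these maps gives a second scaling limit, which is a sphere. In both cases the convergence holds without passing to subsequences.

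For the Brownian map, the proofs of non-degeneracy and of uniqueness of the limit rely on invariance under re-rooting. The spaces considered here have a preferred direction, so that tool is not available. We replace it by a one-dimensional problem about subsequences, explained in Section 1.5.

### 1.2 Relation with other work

The points identified in the Brownian map and its topology were determined in [LG07, LGP08]. Uniqueness of the scaling limit was proved in [LG13, Mie13]. Curien, Miermont and Riera [CMR25] carried out this program for maps with large faces. Other candidates for spheres with non-Brownian exponents appear in [BC17, ACM24]. Those models differ from ours.

Causal triangulations were introduced by Ambjørn and Loll [AL98]; see [DJW10] for their encoding by trees. The closest earlier work is that of Curien, Hutchcroft and Nachmias [CHN20]. For offspring laws with finite variance, they showed that horizontal distances are negligible compared with vertical ones, so the scaling limit is a segment. For stable laws, they showed that the two are comparable, which points to non-trivial limits. Our Lemma 3.1 is a version of their block renormalization.

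Björnberg, Curien and Stefánsson [BCS22] obtained a scaling limit for another causal model without re-rooting invariance. They glue the two sides of the graph of a stable Lévy excursion, whereas we use its height process. Our discrete nets are modeled on Krikun's skeleton decomposition [Kri05], with the slots left empty.

### 1.3 Theorem statement

Fix $\alpha\in(1,2)$ and put
$$\beta=\frac1{\alpha-1}>1,\qquad\text{so that}\qquad 1+\beta=\alpha\beta=\frac{\alpha}{\alpha-1}.$$
Let $\mu$ be an offspring law with mean one and $\mu([k,\infty))\sim c_\mu k^{-\alpha}$. A *planted tree* has a root with exactly one child, from which grows a $\mu$-Galton–Watson tree. Let $T_n$ be a planted tree conditioned to reach height $n$, and write $h(v)$ for the height of $v$.

Order the vertices cyclically by their first visits in the contour. Let $v^+$ be the next vertex after $v$ at height $h(v)$, and $v^\uparrow$ the next vertex at height $h(v)+1$. For $v$ in the top level, $v^\uparrow$ is an extra vertex, the *apex*.

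- The **discrete net** $N_n$ has edges $\{v,v^+\}$ and $\{v,v^\uparrow\}$. It is a planar map. The face above $\{v,v^+\}$ has a top side running from $v^\uparrow$ to $(v^+)^\uparrow$, with one edge for each child of $v$.
- The **causal triangulation** $C_n$ is obtained by triangulating each such face, joining $v$ to all vertices of the top side. It contains $T_n$.

Let $H:[0,\zeta]\to[0,\infty)$ be the height process of an excursion of the spectrally positive $\alpha$-stable process, conditioned on $\sup H\ge1$. View $[0,\zeta]$ as a circle. For $s\le t$, let $[t,s]$ be the arc complementary to $(s,t)$, and set
$$d^\downarrow(s,t)=H_s+H_t-2\min_{[s,t]}H,\qquad d^\uparrow(s,t)=2\min\Big(\max_{[s,t]}H,\ \max_{[t,s]}H\Big)-H_s-H_t. \tag{1.1}$$
These code the stable tree and the geodesic tree of the Lévy net, respectively.

An *excursion interval* is an interval $[s,t]$ with $H>H_s=H_t$ on $(s,t)$. Define two pseudometrics:

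- $D^{\rm net}$ is the largest pseudometric below $d^\uparrow$ that vanishes on the pair of endpoints of each excursion interval. This is the quotient metric of [MS21, Section 3.3].
- $D^{\rm sph}$ is the largest pseudometric below both $d^\uparrow$ and $d^\downarrow$.

Let $\mathcal N_\alpha$ and $\mathcal S_\alpha$ be the associated metric spaces, each with the image $\nu$ of Lebesgue measure.

**Theorem 1.1.** *Give each edge length $1/n$ and each vertex mass $n^{-1-\beta}$. Then $(N_n,C_n)$ converges in law to $(\mathcal N_\alpha,\mathcal S_\alpha)$ in the Gromov–Hausdorff–Prokhorov topology. The limit depends on $\mu$ only through $\alpha$ and a constant factor in $\nu$.*

**Theorem 1.2.** *A.s., $D^{\rm net}(s,t)=0$ if and only if $s$ and $t$ give the same point of the $\alpha$-Lévy net. The space $\mathcal N_\alpha$ is geodesic, is homeomorphic to the Sierpiński carpet, and has Hausdorff dimension $\alpha/(\alpha-1)$.*

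**Theorem 1.3.** *A.s., $D^{\rm sph}(s,t)=0$ if and only if $d^\uparrow(s,t)=0$ or $d^\downarrow(s,t)=0$. The space $\mathcal S_\alpha$ is geodesic, is homeomorphic to the two-sphere, and has Hausdorff dimension $\alpha/(\alpha-1)$.*

By scaling, Theorems 1.2 and 1.3 hold for almost every excursion under the infinite excursion measure.

We call $\mathcal S_\alpha$ the *$\alpha$-stable causal sphere*. Informally, its balls around the apex are the regions above a level of $H$, and their geodesic slices are independent subforests. It therefore has the branching structure studied in [MS21], with $\alpha/(\alpha-1)$ and $1/(\alpha-1)$ in place of the exponents $4$ and $2$. We do not verify the axioms of that paper for it, and nothing below depends on this remark.

### 1.4 Outline

Section 2 collects facts about the trees and translates paths into words. Section 3 contains the main estimate, Proposition 3.3. Section 4 proves Theorem 1.1, and Section 5 proves Theorems 1.2 and 1.3.

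### 1.5 Discrete intuition

Suppose a path in $C_n$ follows a prescribed sequence of heights and moves as far to the right as it can. At each step it goes to the next time at which the contour function takes the required value. So it gets past an interval of contour time essentially when its sequence of heights is *not a subsequence* of the contour on that interval.

Sequences with boundedly many turning points pass to the limit easily. The difficulty is to show that small zigzags give no advantage.

A zigzag of height $\delta$ lets the path cross about one more tree of height $\delta$. That tree reaches height $\eta$ with probability about $(\delta/\eta)^\beta$, and there are $\eta/\delta$ opportunities during a climb of height $\eta$. The chance that any of them matters is thus about $(\delta/\eta)^{\beta-1}$, which is small precisely when $\alpha<2$. A geodesic can seek out the exceptional places, so we will need a union bound over all coarse sequences of heights.

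## 2 Preliminaries

Constants $c,C$ may change from line to line. We omit integer parts. In the chains defined below we ignore additive errors bounded by a constant per link.

### 2.1 The height process

A *branch interval* is a maximal interval on which $H\ge y$, for some $y$, such that $H=y$ at an interior time. Its *floor* is the set of its times at which $H=y$. Its endpoints are limits of endpoints of excursion intervals, so they are at $D^{\rm net}$-distance zero. We use the following known results.

**Proposition 2.1.**

*(a) Let $f_n$ be the contour function of $T_n$. For a suitable normalization of the stable process, $n^{-1}f_n(2n^{1+\beta}\,\cdot)$ converges in law to $H$, uniformly and together with its duration. The function $H$ is Hölder of every order less than $1/(1+\beta)$ [DLG02, Sections 1.4 and 2.5].*

*(b) The floors are Cantor sets with dense union. Two distinct times give the same point of the Lévy net if and only if they are at $d^\uparrow$-distance zero or are the endpoints of an excursion interval or a branch interval. The floors map to disjoint simple loops with diameters tending to zero, and gluing a disk into each loop gives a sphere [DLG05; MS21, Propositions 3.2–3.4 and 3.7].*

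### 2.2 Galton–Watson forests

Let $f$ be the concatenation of the contour functions of i.i.d. planted trees. Its excursions above $0$ reach height $r$ with probability $u_r\asymp r^{-\beta}$ [Sla68]. We realize $T_n$ as the first one reaching $n$. Its mirror image has the same law.

Stopping times refer to the filtration that reveals $f$, together with the number of children of each vertex at its first visit. The branching property gives:

**(F)** *For a stopping time $\tau$ and a level $y$ known at $\tau$, the excursions of $f$ above $y$ that begin at or after $\tau$, once concatenated, form a copy of $f$ independent of the past.*

Fix $a,x>0$. A vertex is *tall* if it has a descendant $an$ levels above it. It is a *branch vertex* if it has two tall children, and a *hub* if it has at least $xn^\beta$ children. A *marked time* is the first visit to a hub or a return to a hub from a tall child. Successive marked times are stopping times.

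**Lemma 2.2.** *Fix $a$. Uniformly in $n$:*

1. *every branch vertex of $T_n$ is a hub, with probability tending to one as $x\to0$;*
2. *for fixed $x$, the number of marked times up to the end of $T_n$ is tight;*
3. *for fixed $x$, no hub has another hub as a descendant within $\varepsilon n$ generations, with probability tending to one as $\varepsilon\to0$.*

*Proof.* We may restrict to heights at most $Mn$. By Wald's identity, the expected number of such vertices visited by the end of $T_n$ is $O(n^{1+\beta})$. A given vertex is a branch vertex but not a hub with probability at most
$$u_{an}^2\sum_{j<xn^\beta}j^2\mu(j)\le C_a\,x^{2-\alpha}n^{-1-\beta}.$$
It is a hub with probability $O(n^{-1-\beta})$, and $\sum_{j\ge xn^\beta}j\mu(j)=O(1/n)$. Hence, on the event that it is a hub, it contributes in expectation $O(n^{-1-\beta})$ tall children and $O(\varepsilon n^{-1-\beta})$ hubs within $\varepsilon n$ generations. Summing over vertices proves all three claims. ∎

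We also use the spinal decomposition [LPP95]. Under $\mathbf P_h$, there is a spine $b_0,\dots,b_h=b$. The vertices $b_1,\dots,b_{h-1}$ have independent size-biased offspring, among which the next spine vertex is uniform. All other children, and $b$, carry independent Galton–Watson trees.

The descendants of $b_y$ that branch off the spine at $b_y$ form a left forest and a right forest. Let $B_y$ be their maximal height above $y$. The $B_y$ are independent, and
$$\mathbf P_h(B_y\ge r)\le Cu_r^{\alpha-1}\le C/r. \tag{2.1}$$
If $b$ is a uniform vertex of $T_n$, then for any event $E$,
$$\mathbf P\big(E,\ |T_n|\ge M^{-1}n^{1+\beta},\ h(b)\le Mn\big)\le CM^2\max_{h\le Mn}\mathbf P_h(E). \tag{2.2}$$

### 2.3 Paths, words and chains

Extend $f_n$ periodically and lift the maps accordingly, keeping a single apex. We identify a vertex with the time of its first visit.

Let $t[y]$ be the first time at or after $t$ at which $f_n=y$. If there is none, $t[y]$ is the apex, which we regard as later than all times. The *line* $\Gamma(t)$ consists of the points $t[y]$ with $y>f_n(t)$. For a vertex, $\Gamma(v)$ is the path $v,v^\uparrow,v^{\uparrow\uparrow},\dots$ Lines are geodesics in both maps. Write $\Gamma_0$ for the line of the root, which passes through the first vertex of every level.

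A *word* is an integer sequence $w=(w_0,\dots,w_L)$ with steps in $\{-1,0,1\}$. Its length is $|w|=L$, its *range* is $\max w-\min w$, and its *runs* are its maximal monotone stretches. Let $\|w\|_k$ be the largest variation of $w$ along a subsequence with at most $k$ increments.

A path $g$ *contains* $w$ if $g(t_i)=w_i$ for some $t_0\le\dots\le t_L$. Otherwise it *avoids* $w$. We use the same terms for a time interval of the contour function.

**Lemma 2.3.** *Let $\gamma$ be a path of length $L$ in the lifted $C_n$, from $u$ to $v$ with $u<v$, that visits neither a root nor the apex. Then $[u,v)$ avoids a word $w$ from $h(u)$ to $h(v)$ with*
$$|w|\le3L,\qquad \min_\gamma h-1\le w_i\le\max_\gamma h,\qquad \|w\|_k\le L+2k\quad\text{for all }k.$$

*Proof.* Match the letters of $w$ at the earliest possible times, starting from $u$. We arrange that, when $\gamma$ is at a vertex $z$, the current matching time is at least $z$ and has height $h(z)$.

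The increments $(-1,+1)$ move the matching time to $z^+$ or beyond. Use them for a horizontal edge. For an upward edge use $(-1,+1,+1)$, which leads to $(z^+)^\uparrow$ or beyond, and hence at least as far as every upper neighbor of $z$. For a downward edge use $(-1)$; every lower neighbor of $z$ is first visited before $z$.

The final matching time is at least $v$, so $[u,v)$ avoids $w$. Each letter is within one of the height of the current vertex, which gives the stated bounds. ∎

Define $d^\uparrow$ and $d^\downarrow$ for $f_n$ as in (1.1). A *hop* joins the two ends of an excursion of $f_n$ above some level. Let $\rho_k^{\rm sph}(s,t)$ be the least length of a chain from $s$ to $t$ with at most $k$ links, each measured by $d^\uparrow$ or $d^\downarrow$. Define $\rho_k^{\rm net}$ in the same way, using links measured by $d^\uparrow$ and hops of length zero.

**Lemma 2.4.** *Suppose $[s,t]$ avoids a nonnegative word $W$ from $y$ to $y'$ with at most $k$ runs. Then*
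$$\rho^{\rm sph}_{k+2}(s[y],t[y'])\le|W|.$$
*If also $f_n(s)=f_n(t)=\min_{[s,t]}f_n\le\min W$, then $\rho^{\rm net}_{2k+2}(s[y],t[y'])\le|W|$.*

*Proof.* Let $y=y_0,y_1,\dots$ be the values at the ends of the runs. Put $\tau_0=s[y_0]$ and $\tau_i=\tau_{i-1}[y_i]$. Each step is a link of length at most $|y_i-y_{i-1}|$.

Since $W$ is avoided, there is a first $j$ with $\tau_j>t$, and then $\tau_j=t[y_j]$. At most two further links, of total length at most $|y_j-y'|$, lead to $t[y']$. This proves the first claim.

For the second, the step that passes $t$ is upward, and the final links run along $\Gamma(t)$. It remains to replace the earlier downward steps. Such a step ends at the right end $\tau_i$ of an excursion above $y_i$, whose left end $s_i$ is at least $s$.

Let $l<i$ be the first index with $\tau_l>s_i$. Then $\tau_l=s_i[y_l]$ and $y_l>y_i$. Follow the chain already constructed to $\tau_l$, descend $\Gamma(s_i)$ to $s_i$, and hop to $\tau_i$. The extra length $y_l-y_i$ is at most the length of $W$ between these two turning points. Induction completes the proof. ∎

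## 3 Removing small zigzags

A *passage* from $y$ to $y'$ is a visit to $y$ followed by a visit to $y'$. We repeatedly use the following observation. If two consecutive intervals contain all words with values in $J$ of lengths at most $L_1$ and $L_2$, respectively, then their union contains all such words of length at most $L_1+L_2$.

### 3.1 A block estimate

**Lemma 3.1.** *There are constants $A$ and $c_*\in(0,1)$ with the following property. Let $1\le s\le r/A$. With probability at least $1/2$, before completing its $A$th passage from $0$ to $2r$, the function $f$ contains every word with values in $[0,2r]$, range at most $s$, and length at most $c_*(r/s)^\beta s$. The same holds for the class of all words with values in $[0,2r]$ and length at most $c_*r$.*

*Proof.* Let $K_0$ be large. Call an excursion *$r$-rich* if it reaches $4r$ and contains all words of length at most $\lceil r/K_0\rceil$ with values in $[r,3r]$.

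We first prove the following implication, with $c_0,C_0$ independent of $K_0$.

> $(*)$ Suppose $r\ge C_0s$, and an excursion is $s$-rich with probability at least $u_{4s}/2$. Then an excursion conditioned to reach $4r$ has probability at least $3/4$ of containing every word with values in $[r,3r]$, range at most $s$, and length at most $c_0(r/s)^\beta s/K_0$.

Consider the first level in $[r/2,3r]$ with fewer than $\lambda r^\beta$ vertices. The probability that there is such a level and the excursion reaches $4r$ is at most
$$u_{r/2}\,\lambda r^\beta u_r\le C\lambda u_{4r}.$$
Fix $\lambda$ so that this is at most $u_{4r}/8$.

If level $js+1$ has at least $\lambda r^\beta$ vertices, then the number of $s$-rich excursions above $js$ dominates a binomial variable with mean at least $2c_0(r/s)^\beta$. The probability that one of these levels has that many vertices but fewer than $c_0(r/s)^\beta$ rich excursions is at most
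$$C(r/s)\,u_{r/2}\exp\big(-c_0(r/s)^\beta/4\big).$$
This is at most $u_{4r}/8$ when $C_0$ is large. Every word in $(*)$ takes its values in $[(j+1)s,(j+3)s]$ for one of these $j$, so $(*)$ follows by concatenation.

Next, an excursion is $r$-rich with probability at least $u_{4r}/2$, for every $r$. For $r\le K_0$ this is immediate, since an excursion reaching $4r$ contains the relevant words of length one. For $r>K_0$, use induction and apply $(*)$ with $s=\lceil r/K_0\rceil$. The length it provides is at least $c_0(K_0/2)^\beta s/K_0$, which exceeds $s$ for large $K_0$ because $\beta>1$. Fix such a $K_0$.

Finally, apply $(*)$ to the first excursion of $f$ reaching $4r$, and retain only the excursions of $f$ above $r$. They form a copy of $f$. By Wald's identity, the expected number of them that reach $3r$ before the end of that first excursion is $u_{2r}/u_{4r}\le C$. With probability at least $3/4$ this number is less than $A$. This proves the first claim. The second follows by taking $s=\lfloor r/A\rfloor$ and decreasing $c_*$. ∎

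### 3.2 Climbing with small zigzags

**Lemma 3.2.** *Let $m\ge1$, $\delta\ge A$ and $\delta\le\sigma\le h$. Outside an event of probability*
$$Cm\,(h/\delta)(\delta/\sigma)^\beta,$$
*there are consecutive intervals $I_j$, for $0\le j\le(h-\sigma)/\delta$, all ending before $f$ first reaches $h$, such that $I_j$ contains every word of length at most $m\delta$ with values in $[j\delta,(j+8)\delta]$.*

*Proof.* Starting at the end of $I_{j-1}$, examine complete excursions above $j\delta$ until the required words have all occurred. This defines $I_j$, which ends at height $j\delta$.

By (F) and Lemma 3.1 with $r=4\delta$, the expected number of excursions examined is at most $Cm\delta^\beta$. By Wald's identity, the probability that one of them has height at least $\sigma$ is at most $Cm(\delta/\sigma)^\beta$. If none does, then $f<j\delta+\sigma\le h$ throughout $I_j$. Sum over $j$. ∎

### 3.3 Coarse words

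**Proposition 3.3.** *Given $R,\varepsilon,p>0$, there is an integer $k$ such that for all large $n$ there is a set $\mathcal G$ of finite paths with the following properties.*

*(a) For every stopping time $\tau$, with probability at least $1-p$, all the paths $f|_{[\tau,t]}$ belong to $\mathcal G$.*

*(b) Suppose that $g$ and its time reversal belong to $\mathcal G$, and that $g$ avoids a word $w$ with $|w|\le Rn$ and values in $[0,Rn]$. Then $g$ avoids a nonnegative word $W$ with the same endpoints, at most $k$ runs, and*
$$|W|\le\|w\|_k+\varepsilon n.$$

*Proof.* We choose $\kappa$ small, and then $K$, $M$ and $j_0$ large, in that order. Put $\theta=\frac12\min(1,\beta-1)$. A *scale* is an integer $N=K^j$ with $j_0\le j<j_0+M$. At scale $N$, set
$$\eta=Rn/N,\qquad\sigma=\kappa\eta,\qquad\delta=\eta/K.$$

*Step 1: Choosing a scale.* Pad $w$ with zero steps so that its length is $Rn$. Let $\ell_j$ be its affine interpolation on $K^j$ equal pieces. The functions $\ell_{j+1}'-\ell_j'$ are orthogonal in $L^2$, and their squared norms sum to at most $Rn$. So one of our $M$ scales satisfies
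$$\|\ell_{j+1}'-\ell_j'\|_2^2\le Rn/M.$$

Call a piece of length $\eta$ *regular* if $|\ell_{j+1}-\ell_j|\le\delta$ on it. Then $w$ is within $2\delta$ of its affine interpolation on that piece. By Cauchy–Schwarz, each irregular piece contributes at least $\delta^2/\eta$ to the squared norm. There are therefore at most $K^2N/M$ irregular pieces. Cut them into words of length at most $c_*\sigma$. For large $M$, this produces at most $N$ words.

*Step 2: Tasks.* A *task* is a set of words, and a *program* is a finite sequence of tasks. A path *performs* a program if it splits into consecutive intervals, each containing all the words of the corresponding task. This notion is preserved when both path and program are reversed.

For $y,y'\in\sigma\mathbf Z_{\ge0}$, we use four kinds of task.

- **Short:** words with values in $[y,y+2\sigma]$ and length at most $c_*\sigma$.
- **Flat:** words with values in $[y,y+2\sigma]$, length at most $\eta$, and range at most $5K^{-\theta}\eta$.
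- **Up:** words of length $\eta$ with values in $[y,y'-\sigma]$ that stay within $2\delta$ of their affine interpolation and rise by at least $K^{-\theta}\eta$. Here $y'-y\le\eta+4\sigma$.
- **Down:** the reversals of the words of an up task.

By Step 1, $w$ is a concatenation of words from a program with at most $2N$ tasks. Choose the windows as small as possible. A regular piece with increment $\Delta$ that is assigned to an up or down task then has $y'-y\le|\Delta|+4\sigma$.

Consecutive tasks have levels within $C\eta$ of each other. Hence the family $\mathcal P_1$ of programs arising at scale $N$ has at most $e^{C\mathcal E}$ members, where $\mathcal E=N\log(1/\kappa)$.

*Step 3: Replacing tasks by passages.* Fix a program. Starting at $\tau$, perform each task as early as possible. The completion times are stopping times.

Associate to a short or flat task the passage from $y$ to $y+2\sigma$, and to an up task the passage from $y$ to $y'$. Let $G$ be one plus the number of these passages completed after the task begins and strictly before it is finished. Replacing the task by $G$ repetitions of its passage can only delay its completion. Thus any path $f|_{[\tau,t]}$ that performs the modified program also performs the original one. Other tasks are left unchanged.

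For short and flat tasks, (F) and Lemma 3.1 give
$$\mathbf P(G>Am\mid\text{past})\le2^{-m}.$$
For flat tasks this requires $c_*(\sigma/s)^\beta s\ge\eta$ with $s=5K^{-\theta}\eta$, which holds for large $K$.

Now consider an up task. Cut each of its words where the affine interpolation crosses a multiple of $\delta$. The resulting subwords have length at most $K^\theta\delta+1$. They lie, in order, in the windows of Lemma 3.2, with at most four subwords in each window. That lemma, with $m=5K^\theta$, shows that the entire task is performed before the next passage is completed, except with probability
$$q\le C\kappa^{-\beta}K^{1+\theta-\beta}.$$
Choose $K$ so that $q\le e^{-1/\kappa}/2$. By (F), $\mathbf P(G>m\mid\text{past})\le q^m$.

Define the cost of the replacement as
$$S=\sum_{\text{short, flat}}G+\kappa^{-1}\sum_{\text{up}}(G-1).$$
Each $G$ is known when its task is finished. The conditional tail bounds therefore give $\mathbf E\,e^{\lambda S}\le C^{N}$, for constants $\lambda>0$ and $C$ depending only on $\mu$. By a union bound, there is $C_1$ such that $S\le C_1\mathcal E$ for every program in $\mathcal P_1$, except with probability $e^{-N}$.

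Let $\mathcal P_2$ consist of the reversals of all programs obtained from $\mathcal P_1$ by replacements of cost at most $C_1\mathcal E$. The number of choices of multiplicities is at most $e^{C\mathcal E}$, so $|\mathcal P_2|\le e^{C\mathcal E}$. In these programs, the former down tasks are up tasks, and everything else is a repeated passage. The same argument replaces these up tasks at cost at most $C_2\mathcal E$, except with probability $e^{-N}$.

Let $\mathcal G$ be the set of paths $g$ with the following property. At every scale, each program in $\mathcal P_i$, for $i=1,2$, has a replacement of cost at most $C_i\mathcal E$ such that $g$ performs the program if it performs the replacement. Taking $j_0$ large gives (a).

*Step 4: Constructing $W$.* Since $g$ avoids $w$, it does not perform the program of $w$. Apply the defining property of $\mathcal G$ first to $g$ and then to its reversal. We obtain a program consisting only of repeated passages that $g$ does not perform.

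Let $W$ run through these passages in order, connecting them monotonically and using the endpoints of $w$. Then $g$ avoids $W$. The first passage for a regular piece with increment $\Delta$, together with its connections, costs at most $|\Delta|+C\sigma$. Each passage for a short or flat task costs $O(\sigma)$, and each additional passage for an up or down task costs $O(\eta)=O(\sigma/\kappa)$. Hence
$$|W|\le\|w\|_N+C\sigma\mathcal E=\|w\|_N+CR\kappa\log(1/\kappa)\,n.$$
The number of runs is at most $C\mathcal E$. The constants do not depend on $\kappa$, so a small enough $\kappa$ gives (b). ∎

## 4 Tree gluing and the scaling limits

### 4.1 Upper bounds and limits of chains

If $v$ is the $j$th vertex of $T_n$, it is first visited at time $2j-h(v)$. The rescaled first-visit times are thus asymptotically uniformly spread over $[0,\zeta]$. Through them, we regard the rescaled graph distances as functions of two times.

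Following two lines until they merge bounds both graph distances by $d^\uparrow+2$. So these functions are tight for the uniform topology. Pass to a subsequence along which they converge, jointly with the contour, to continuous pseudometrics $\widetilde D^{\rm net}$ and $\widetilde D^{\rm sph}$. By Skorokhod's theorem we may assume that the convergence is a.s., and we include the tight variables of Lemma 2.2 in the coupling.

It suffices to prove that $\widetilde D^{\rm net}=D^{\rm net}$ and $\widetilde D^{\rm sph}=D^{\rm sph}$. The correspondence given by time then has vanishing distortion and couples the measures, which proves Theorem 1.1.

Both limits are at most $d^\uparrow$. Also $\widetilde D^{\rm sph}\le d^\downarrow$, because $C_n$ contains $T_n$.

Let $[s,t]$ be an excursion interval. Take a vertex visited in its middle, and let $v$ be its ancestor at height $(H_s+\varepsilon)n$. For small $\varepsilon$ and large $n$, the first and last visits to $v$ are close to $s$ and $t$. The vertex $v$ is adjacent to $v^+$. Moreover, $v^+$ lies on the line of the first vertex discovered after the last visit to $v$, and $o(n)$ levels above it. Thus $\widetilde D^{\rm net}(s,t)=0$. We conclude that
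$$\widetilde D^{\rm net}\le D^{\rm net},\qquad\widetilde D^{\rm sph}\le D^{\rm sph}. \tag{4.1}$$

**Lemma 4.1.** *Finitely many excursions of $H$ above a common floor correspond, for large $n$, to distinct children of a single vertex. Every limit of hops is a pair at $D^{\rm net}$-distance zero.*

*Proof.* Take a vertex near the top of each excursion. The common ancestors of consecutive pairs are branch vertices for some $a>0$, and their heights differ by $o(n)$. Successive ones lie on a common ancestral line, so they coincide by Lemma 2.2.

Suppose hops converge to $s<t$, and $[s,t]$ is not an excursion interval. Then it lies in a branch interval and contains two excursions above the floor. If it were not the whole branch interval, there would be a third excursion outside it. The vertex common to all three would then lie both inside and strictly below the subtree spanned by the hop, which is impossible. ∎

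By compactness, chains with a bounded number of links have subsequential limits. By Lemma 4.1, the limits are admissible chains for $D^{\rm net}$ or $D^{\rm sph}$. It therefore remains to prove the following, for two independent uniform vertices $b,b'$ and each of the two graph distances $d_n$:

> For every $\varepsilon>0$ there is $k$ such that, for large $n$, with probability at least $1-\varepsilon$,
> $$\rho_k(b,b')\le d_n(b,b')+\varepsilon n. \tag{4.2}$$

This reverses (4.1) at almost every pair of times, and hence everywhere by continuity. Below, "with high probability" means with probability as close to one as desired, after the parameters have been chosen.

### 4.2 Causal triangulations

Choose $R$ so that, with high probability, $Rn$ exceeds three times the diameter of $N_n$. Choose $\vartheta$ so that, with high probability, $f_n$ oscillates by at most $\varepsilon n$ on every interval of length $2\vartheta n^{1+\beta}$.

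Apply Proposition 3.3(a) at the multiples of $\vartheta n^{1+\beta}$ in the forest. The number of these times before the end of $T_n$ is tight. Do the same for the mirror image. Taking $p$ small, we find that with high probability every sufficiently long interval $[s,t]$ of $T_n$ can be shortened, by at most $\vartheta n^{1+\beta}$ at each end, to an interval $[s',t']$ to which Proposition 3.3(b) applies.

Shortening preserves avoidance. It also moves $s[y]$ and $t[y]$ by chains of length $O(\varepsilon n)$, for every $y$. Indeed, $s[y]=s'[y]$ unless $f_n$ takes the value $y$ on $[s,s']$.

Now take a geodesic of $C_n$. We may assume that it meets $\Gamma_0$ in a subpath or not at all. It then consists of a segment of $\Gamma_0$ and at most two other parts, each of which lifts to one period. Up to deleting an end edge, Lemma 2.3 applies to each of these parts. It gives a word $w$ from $y$ to $y'$, avoided by an interval $[s,t]$ of that period, such that the endpoints of the part are $s[y]$ and $t[y']$.

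If the part has length $L$, Proposition 3.3 and Lemma 2.4 join its endpoints by a chain with boundedly many links and length at most $L+2k+C\varepsilon n$. If $[s,t]$ is too short to be shortened as above, the same bound follows directly from the oscillation estimate. This proves (4.2) for $C_n$.

### 4.3 Discrete nets

In a net, a path cannot cross a face. The chain in Lemma 2.4 must therefore respect a floor. We show that all significant horizontal motion takes place above finitely many floors.

Work in the lifted net. For a vertex $v$, put $\partial v=\Gamma(v)\cup\Gamma(v^+)$. These two lines run on either side of the descendants of $v$ and merge just above the highest one. Every edge of the net is horizontal or follows a line, and only a first child has an edge going down. This gives two separation properties:

- A path leaving the descendants of a block of consecutive siblings meets one of the two lines bounding the block.
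- A path passing from one side of $\Gamma(v)$ to the other either meets it or descends below $h(v)$.

Also, points of $\partial v$ at heights $y,y'$ are joined by a chain of length at most $y+y'-2h(v)$: descend to the level of $v$, hop if necessary, and climb.

A *gap* at a branch vertex $c$ is an interval between two visits to $c$. It must begin at the first visit or just after a tall child, and end at the last visit or just before a tall child.

**Lemma 4.2.** *Fix $a,\varepsilon>0$. There is $k$ such that the following holds with high probability. Let $[s,t]$ be a gap at $c$. Any geodesic of length $L$ from $\Gamma(s)$ to $\Gamma(t)$ that stays strictly above $h(c)$ has endpoints at $\rho_k^{\rm net}$-distance at most $L+\varepsilon n$.*

*Proof.* By Lemma 2.2, we may assume that every gap begins at a marked time and ends at a marked time of the mirror image. The number of these times is tight. By (F) and Proposition 3.3(a), with high probability every path $f_n|_{[s,t]}-h(c)$ and its reversal belong to $\mathcal G$.

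If either endpoint of the geodesic lies above the maximum of $f_n$ on the gap, then both endpoints lie on one line, and there is nothing to prove. Otherwise, Lemma 2.3 gives a word with values at least $h(c)$ that the gap avoids. Apply Proposition 3.3(b) and the second part of Lemma 2.4. ∎

Let $b_0,\dots,b_{h(b)}=b$ be the ancestors of $b$. Consider a geodesic $\gamma$ from a point of $\partial b_{y_0}$ to $b$. For $y\ge y_0$, let $\tau_y$ be its first visit to $\partial b_y$. These times are nondecreasing in $y$.

For $s\ge20an$, call a level $y$ *$s$-shielded* if there is $y_1\in[y-s,y-s/2]$ such that:

1. each of the two side forests at $b_{y_1}$ stays below $y+3.5s$ and contains every word of length at most $30s$ with values in $[y_1,y+3s]$;
2. $B_z<s$ for all other $z\in[y-s,y+s]$, and $B_z<s/20$ for $z\in[y,y+an]$.

**Lemma 4.3.** *If $y$ is $s$-shielded and $y_0+s\le y\le h(b)-s$, then $\tau_y=\tau_{y+an}$.*

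*Proof.* Suppose not. Then $\gamma(\tau_y)\notin\partial b_{y+an}$, so its height is at most $y+s/10$.

Let $z$ be the last point of $\gamma$ on $\partial b_{y_1}$ up to time $\tau_{y_1+1}$. The next part of $\gamma$ crosses one of the side forests at $b_{y_1}$. The two lines bounding that forest merge at a point $m$ of height between $y+3s$ and $y+3.5s$. By condition 2, the line from $m$ upward belongs to $\partial b_{y+s}$. Thus $z$ is below $m$.

If the crossing stayed below $y+3s$, Lemma 2.3 and condition 1 would give it length at least $10s$. The route through $m$ has length at most $9s$. So the crossing reaches $y+3s$.

Let $h_2$ be the height of $\gamma(\tau_{y+s})$. Between $z$ and this point, $\gamma$ reaches $y+3s$ and then descends to $y+s/10$. Its length is therefore at least
$$(y+3s-h(z))+(h_2-y)+2.8s.$$
Instead, one can climb from $z$ to $m$, descend to level $y+s$, cross one horizontal edge if necessary, and climb $\partial b_{y+s}$. This has length at most
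$$(y+3s-h(z))+(h_2-y)+2s+1,$$
a contradiction. ∎

**Lemma 4.4.** *For every $\varepsilon>0$ there is $\Lambda$ such that, for every $a>0$ and all large $n$, each level $y\in[\Lambda an,h-\Lambda an]$ is $s$-shielded for some $s\le\Lambda an$ with $\mathbf P_h$-probability at least $1-\varepsilon$.*

*Proof.* Fix $s$, and let $m$ be a large constant multiple of $s^\beta$. A forest with between $m$ and $2m$ trees satisfies condition 1 with probability bounded below. To see this, note that by Lemma 3.1 it contains the required words with probability at least $3/4$. This event depends only on the levels up to $y+3s$. With probability at least $3/4$, the forest has at most $8m$ vertices at that level. Given both events, it dies within $s/2$ more levels with probability bounded below.

A spine vertex has between $m$ and $2m$ children on each side with probability at least $c/s$. Together with (2.1), this shows that, with probability at least some $c_1>0$, condition 1 holds for some $y_1$ and $B_z<s$ at all other levels of $[y-s,y+s]$.

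Use the scales $s_j=L^jan$ for $1\le j\le J$. At scale $s_j$, disregard the levels within $s_{j-1}$ of $y$. We obtain $J$ independent events, each of probability at least $c_1$. The probability that, for some $j$, a disregarded level has $B_z\ge s_j/20$ is at most $CJ/L$. Choose $J$ and then $L$ large, and put $\Lambda=L^J$. ∎

**Proposition 4.5.** *For $\varepsilon>0$ there is $k$ such that, with high probability, the endpoints of every geodesic $\gamma$ from any $\partial b_{y_0}$ to the uniform vertex $b$ are at $\rho_k^{\rm net}$-distance at most $|\gamma|+\varepsilon n$.*

*Proof.* Take $\Lambda$ from Lemma 4.4 with a small parameter $\varepsilon'$, and then take $a$ small. Let $y_*$ be the largest multiple of $an$ below $h(b)-\Lambda an$, or let $y_*=y_0$ if $y_0$ is larger.

After $\tau_{y_*}$, replace $\gamma$ by a descent to $b_{y_*}$ and a $d^\uparrow$-link to $b$. By (2.1) and (2.2), the extra length divided by $n$ tends to zero in probability as $a\to0$.

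Cut $[y_0,y_*]$ at multiples of $an$. Call a resulting interval *active* if $\tau_y$ differs at its two ends. Inactive intervals contribute nothing to $\gamma$. Cut each active interval further, before and after every level $z$ with $B_z>an$. There are two kinds of piece.

*A piece from $y$ to $y'$ with no such level in $[y,y')$.* The sets $\partial b_y$ and $\partial b_{y'}$ agree above height $y'+an$. If the piece is nontrivial, it starts below that height. Climb to $\partial b_{y'}$, descend to level $y'$, hop if necessary, and climb to $\gamma(\tau_{y'})$. The extra length is at most $Can$.

*A piece from $y$ to $y+1$ with $B_y>an$.* Here $b_y$ is a branch vertex. Split the piece at its last visit to $\partial b_y$. The first part either has both ends on one line, or descends to level $y$, since it avoids $\partial b_{y+1}$. In either case a chain along $\partial b_y$ is no longer. The second part crosses a gap at $b_y$, so Lemma 4.2 applies.

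Let $N_I$ be the number of levels $z$ in the interval $I$ with $B_z>an$. By Cauchy–Schwarz, the total error from pieces of the first kind is at most
$$Can\sum_{I\text{ active}}(1+N_I)\le Cn\,\big(a\,\#\{I\text{ active}\}\big)^{1/2}\Big(a\sum_I(1+N_I)^2\Big)^{1/2}.$$
For $h\le Mn$, the last sum multiplied by $a$ has bounded $\mathbf P_h$-expectation, by (2.1). By Lemma 4.3, an active interval either starts at an unshielded level or lies within $(\Lambda+1)an$ of $y_0$. So Lemma 4.4 and (2.2) make this error an arbitrarily small multiple of $n$, with high probability and simultaneously for all $\gamma$ and $y_0$.

Now $a$ is fixed, and the number of pieces is tight. Choose the error in Lemma 4.2 small enough to absorb the pieces of the second kind. ∎

*Proof of Theorem 1.1.* It remains to prove (4.2) for the net. If a geodesic from $b'$ to $b$ meets $\Gamma_0$, split it at its first and last visits and apply Proposition 4.5 to the two end parts.

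Otherwise, let $c$ be the most recent common ancestor of $b'$ and $b$. Let $v'$ and $v$ be its children leading to them, with $v'$ on the left, say. For small $a$, both are tall with high probability, since typical points of the stable tree are leaves.

Split the geodesic at its first visit to $\partial v$ and at its last visit to $\partial v'$ before that. Proposition 4.5 handles the two end parts.

By the separation properties, the middle part has one of two forms. It may cross the gap between $v'$ and $v$. Otherwise, it crosses the gap to the left of $v'$, passes from $\Gamma(c)$ to $\Gamma(c^+)$ by descending to level $h(c)$ or lower, and crosses the gap to the right of $v$. Lemma 4.2 handles the gaps, and a chain along $\partial c$ handles the descent. This proves (4.2). ∎

## 5 Geometry of the limiting spaces

### 5.1 Identified points and topology

**Lemma 5.1.** *Given $a,p>0$, there is $r>0$ such that for large $n$, with probability at least $1-p$, the following hold.*

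*(i) Every interval on which $f_n$ passes between $y-an$ and $y+an$, in either direction, contains every word of length at most $rn$ that starts within $an/4$ of $y$.*

*(ii) The interval from the end of a tall child of a vertex $c$ to the end of a later tall child contains every word of length at most $rn$ with values in $[h(c),h(c)+an/2]$.*

*Proof.* For an upward passage in (i), choose multiples $y_0<y_1<y_2$ of $an/8$ with
$$y-an\le y_0,\qquad y_1\le y-an/2,\qquad y+5an/8\le y_2\le y+an.$$
The passage includes the initial part of an excursion above $y_0$, up to its first visit to $y_2$.

Consider the first visits to $y_1$ within excursions above $y_0$. They are stopping times, and their number over all choices of grid levels is tight. At each one, apply Lemma 3.2 to the subsequent excursions above $y_1$, with $m=1$, $\delta=rn$ and $\sigma=an/8$. The failure probability is at most $C_ar^{\beta-1}$.

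Downward passages follow by mirror symmetry. For (ii), apply the same lemma at the marked times, using Lemma 2.2. ∎

*Proof of the identification claims in Theorems 1.2 and 1.3.* Suppose $D^{\rm sph}(s,t)=0$. Then $H_s=H_t=y$, since $|H_s-H_t|$ is a pseudometric below both $d^\uparrow$ and $d^\downarrow$.

If both $d^\uparrow(s,t)$ and $d^\downarrow(s,t)$ are positive, then each arc between $s$ and $t$ goes above $y+2a$ and below $y-2a$, for some $a>0$. By Lemma 2.3, a path of length at most $rn/3$ between corresponding vertices of $C_n$ would produce a short word avoided by one of these arcs. This contradicts Lemma 5.1(i).

Thus, outside an event of probability $p$, all such pairs have distance at least $r/3$ in the limit. Letting $p\to0$, and then $a\to0$, proves the claim for $D^{\rm sph}$.

Now suppose $D^{\rm net}(s,t)=0$. Since $D^{\rm sph}\le D^{\rm net}$, Proposition 2.1(b) leaves only one case to exclude. In it, $s<t$ lie in the floor of a branch interval $[g,d]$, the interval $(s,t)$ contains a floor point, and $(s,t)\ne(g,d)$. Suppose $g<s$; the case $t<d$ is the same with the roles of $s$ and $t$ exchanged.

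The floor is a Cantor set, so we can choose two excursions above it with closures in $(g,s)$, and two with closures in $(s,t)$. By Lemma 4.1, they correspond to children $v_1<v_2<v_3<v_4$ of a single vertex $c$, all tall for some $a>0$.

A vertex visited near time $s$ descends from a child between $v_2$ and $v_3$. A vertex visited near time $t$ comes after the subtree of $v_4$. By separation, any net path joining them crosses from $\Gamma(v_2^+)$ to $\Gamma(v_1^+)$, or from $\Gamma(v_3^+)$ to $\Gamma(v_4^+)$, while staying above $h(c)$. If the path has length at most $rn/3$, with $r$ small, Lemma 2.3 contradicts Lemma 5.1(ii). Hence $D^{\rm net}(s,t)>0$. ∎

Both pseudometrics are continuous. By compactness, the metric spaces are therefore homeomorphic to the corresponding topological quotients of the circle. They are geodesic because they are limits of graphs with vanishing edge lengths.

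By Proposition 2.1(b), $\mathcal N_\alpha$ is a sphere from which the interiors of disjoint closed Jordan disks have been removed. The disks have dense union, and their diameters tend to zero. Whyburn's theorem [Why58] states that such a space is homeomorphic to the Sierpiński carpet.

Topologically, $\mathcal S_\alpha$ is obtained from that sphere by collapsing each closed disk to a point. This is a closed equivalence relation whose classes are connected and do not separate the sphere. By Moore's theorem, in the form stated in [MS21, Proposition 3.5], the quotient is a sphere.

### 5.2 Hausdorff dimension

Both spaces are images of $[0,\zeta]$ under maps that are Hölder of every order less than $1/(1+\beta)$. Their dimensions are thus at most $1+\beta$. Since $\mathcal S_\alpha$ is a $1$-Lipschitz image of $\mathcal N_\alpha$, it suffices to prove the lower bound for $\mathcal S_\alpha$.

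Work under $\mathbf P_h$. Take $A\le r<h$ and put $y=h-r$. Reveal the excursions above $y$ to the right of the one containing $b$, until they contain every word of length at most $c_*r$ with values in $[y,y+2r]$. Do the same on the left. If the tree runs out, complete the sequences with independent excursions.

Let $V$ count the vertices joined to $b$ by a path of length at most $c_*r/3$ that avoids $\Gamma_0$. By Lemma 2.3, they all lie below height $y+2r$, in a revealed excursion or in the one containing $b$.

By Lemma 3.1, the expected number of revealed excursions is $O(r^\beta)$. Each has on average $2r$ vertices in the relevant levels. In the excursion containing $b$, the number of side children of the spine is a sum of at most $r$ independent variables with tails $O(j^{1-\alpha})$. It exceeds $\lambda r^\beta$ with probability at most $C\lambda^{1-\alpha}$. Each side child contributes on average at most $2r$ vertices. Markov's inequality now gives
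$$\mathbf P_h\big(V>\lambda^2r^{1+\beta}\big)\le C\lambda^{1-\alpha}\qquad(\lambda\ge1).$$

Take $r=2^{-j}n$ and $\lambda=2^{j\varepsilon}$. Transfer the estimate to $T_n$ by (2.2), pass to the limit by Theorem 1.1, and apply the Borel–Cantelli lemma. For $\nu$-almost every point $z$ outside the limit of $\Gamma_0$, we obtain
$$\nu(B(z,\varrho))\le\varrho^{1+\beta-3\varepsilon}\qquad\text{for all sufficiently small }\varrho.$$
The limit of $\Gamma_0$ is a single geodesic. Its complement is a nonempty open set, and so has positive mass. The mass distribution principle gives $\dim\mathcal S_\alpha\ge1+\beta-3\varepsilon$. Letting $\varepsilon\to0$ completes the proofs of Theorems 1.2 and 1.3. ∎
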